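\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\X{{\mathcal X}}
\def\g{{\mathfrak g}}
\def\p{{\mathbf p}}
\def\G{\Gamma}
\def\s{\sigma}
\def\Sp{{\mathrm{Sp}}}
\def\SL{{\mathrm{SL}}}
\def\SO{{\mathrm{SO}}}
\def\OO{{\mathrm{O}}}
\def\Ehat{\widehat{E}}
\newcommand\rad{\operatorname{rad}}
\newcommand\rank{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\begin{document}

\title[The completion for the space of smooth hypersurfaces]{On the completion of the fundamental group of the space of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

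\begin{abstract}
We prove that the first cohomology of the space of smooth hypersurfaces of dimension $n\geq 2$ and degree $d\geq 3$ vanishes with coefficients in every algebraic representation of the monodromy group, except for cubic surfaces and cubic threefolds, where the statement is false. This determines the relative completion of the fundamental group outside these two cases.
\end{abstract}

\maketitle

\section{Introduction}

Let $U_{n,d}$ be the space of smooth complex hypersurfaces of degree $d\geq 3$ in $\P^{n+1}$. Fix a point $X$ of it, and let $V$ be the primitive part of $H^n(X,\C)$. Denote by $G$ the Zariski closure of the monodromy group in $\mathrm{GL}(V)$. Except for cubic surfaces, where it is finite, $G$ is $\OO(V)$ for even $n$ and $\Sp(V)$ for odd $n$ \cite{bea,del}. The completion of $\pi_1(U_{n,d})$ relative to $G$ is an extension of $G$ by a prounipotent group. Its generators are given by the groups $H^1(U_{n,d},M)$, where $M$ runs over the irreducible algebraic representations of $G$. The same groups control the normal functions of cycles on the powers of the universal hypersurface.

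For the moduli space of curves, the corresponding groups are known. For $g\geq 3$, Hain \cite{hain1} deduced from Johnson's theorem \cite{joh2} that only the third fundamental representation contributes. For $g=2$, Watanabe \cite{wat} used a nonvanishing theorem of Petersen \cite{pet} to show that only the representation of highest weight $(2,2)$ does. In \cite{hain4}, Hain proposed extending the Hodge theory of mapping class groups to fundamental groups of moduli spaces of higher dimensional varieties, and of hypersurfaces in particular. The first problem in this direction is to compute $H^1(U_{n,d},M)$ for all $M$.

The vanishing theorems for arithmetic groups do not solve it, because Carlson and Toledo \cite{ct} showed that the kernel of the monodromy representation is large. Nori's connectivity method \cite{nori} treats one $M$ at a time. Applied to the $r$th power of the universal hypersurface, it requires $d$ to be large compared with $r$, so for a fixed degree it reaches only finitely many $M$. We will prove the following.

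\begin{bigtheorem}\label{main}
Suppose that $n\geq 2$, $d\geq 3$, and $(n,d)\neq(2,3),(3,3)$. Then
$$H^1(U_{n,d},M)=0$$
for every finite dimensional algebraic representation $M$ of $G$. Equivalently, the relative completion of $\pi_1(U_{n,d})$ is $G$.
\end{bigtheorem}

\begin{bigcorollary}\label{cor}
Under the same hypothesis, the local system attached to $M$ has no infinitesimal deformations. If $M$ is defined over $\Q$ and $M^G=0$, then every admissible extension over $U_{n,d}$ of $\Q$ by a Tate twist of the variation of Hodge structure $M$ splits.
\end{bigcorollary}

Both exceptions are necessary. The monodromy cover of $U_{2,3}$ carries nonconstant units, the cross ratios of \cite{nar}, so its first Betti number is positive. Over $U_{3,3}$, the Fano surface of lines defines a nontorsion normal function \cite{cnp}. We do not determine the completion in these two cases, or for plane curves.

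The proof has three parts. First, a lemma on three hyperplanes shows that a cocycle which is algebraic on the local fundamental group of one small singularity is algebraic everywhere. The lemma does not depend on $M$, and this is why no large degree is needed. Second, we study that singularity, which is $Q_{10}$ for even $n$ and $E_6$ for odd $n$. For $Q_{10}$ we use the technique applied to $\mathcal M_2$ in \cite{pet,wat}: a class is determined by its residue along a divisor in a locally symmetric variety, and the Gysin image of the residue is detected at the Baily--Borel boundary. Third, a rank computation excludes the one residue that survives locally.

In sections 2 and 3, we will recall L\"onne's presentation and the monodromy representations. In section 4, we will review relative completion and state a theorem on Brieskorn--Pham polynomials. Section 5 contains the three hyperplanes lemma. In sections 6 and 7, we will treat $Q_{10}$ and $E_6$, and in section 8 we will finish the proofs. All representations are finite dimensional over $\C$, and those of algebraic groups are algebraic.

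\section{Discriminant complements of Brieskorn--Pham polynomials}

For an isolated hypersurface singularity $f$, let $\Pi(f)$ be the local fundamental group of the complement of the discriminant in its semiuniversal deformation. It is unchanged when squares of new variables are added to $f$. Its meridians are all conjugate. If $F$ is a Morsification with distinct critical values, then loops in the line $\{F-t\}$ generate $\Pi(f)$.

For $\p=(p_1,\dots,p_m)$, put $f_\p=\sum x_\nu^{p_\nu+1}$ and $\Pi(\p)=\Pi(f_\p)$. We call
$$I(\p)=\prod_\nu\{0,\dots,p_\nu-1\}$$
the \emph{box} with sides $p_\nu$, and order it coordinatewise. Write $i\to j$ if $j-i\in\{0,1\}^m\setminus\{0\}$, and in that case call $i$ and $j$ \emph{adjacent}. The sets of pairwise adjacent points form the standard triangulation of the solid box.

Hefez and Lazzeri \cite{hl} use a Morsification $F_1(x_1)+\dots+F_m(x_m)$ in which the critical values of each $F_{\nu+1}$ are much smaller than those of $F_\nu$. The critical values then form nested clusters. The path to the value with index $i$ runs to the $i_1$th cluster, then inside it to the $i_2$th subcluster, and so on. Let $\s_i$ be the resulting meridian.

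\begin{theorem}[L\"onne \cite{lon1}]\label{lonne}
The group $\Pi(\p)$ has the presentation with generators $\s_i$, $i\in I(\p)$, and the following relations:
\begin{enumerate}
\item $\s_i\s_j=\s_j\s_i$ if $i,j$ are not adjacent;
\item $\s_i\s_j\s_i=\s_j\s_i\s_j$ if $i,j$ are adjacent;
\item $\s_k$ commutes with $\s_i\s_j\s_i^{-1}$ if $i\to j\to k$ and $i\to k$.
\end{enumerate}
\end{theorem}

Given (2), relation (3) is equivalent to the usual form $\s_i\s_j\s_k\s_i=\s_j\s_k\s_i\s_j$. The presentation is symmetric under permutations of the coordinates, and an inclusion of boxes induces a homomorphism of groups. For $S\subset I(\p)$, put $\Pi_S=\langle\s_i:i\in S\rangle$.

Let $E$ be the vector space with basis $e_i$, $i\in I(\p)$, and let $E_S$ be the span of the $e_i$ with $i\in S$. Put $\ell(e_i,e_j)=1$ if $i=j$ or $i\to j$, and $\ell(e_i,e_j)=0$ otherwise. For a sign $\eta$, define
$$(x,y)=\ell(x,y)+\eta\,\ell(y,x),\qquad T_v(x)=x-(v,x)v.$$
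Up to signs, $E$ is the complexified Milnor lattice of a stabilization of $f_\p$ whose fibers have dimension $n$ with $(-1)^n=\eta$, and the monodromy of $\s_i$ is $T_{e_i}$ \cite{hl,pham}.

\begin{lemma}\label{adjacency}
Let $\p=(\p',\p'')$ with $\p'=(2,2)$ or $(3,2)$. Let $J\subset I(\p')$ be connected, and let $Y$ be the simple singularity whose root lattice is spanned by the $e_j$, $j\in J$, for $\eta=1$. There is a homomorphism
$$\Pi(Y+f_{\p''})\to\Pi(\p)$$
with image $\Pi_S$, where $S=J\times I(\p'')$. It sends meridians to meridians and, compatibly with their vanishing cycles, identifies the Milnor lattice with $E_S$.
\end{lemma}

\begin{proof}
Write the Morsification as $F'+F''$. Let $D$ be a disc neighborhood of the union of the paths of $F'$ indexed by $J$. Since the paths are nested, $\Pi_S$ is generated by the loops in $D$ that avoid the critical values of $F'+F''$.

The singularity $f_{\p'}$ is $D_4$ or $E_6$. Its Lyashko--Looijenga map is finite, and is a covering over the configurations of distinct values \cite{loo1}. So a motion of the critical values that shrinks $D$ to a point lifts to a convergent deformation of $F'$. In the limit, the Milnor lattices of the critical points over that point form an orthogonal decomposition of the lattice spanned by the $e_j$, $j\in J$. As $J$ is connected, there is one such critical point, and it has type $Y$. Keep $F''$ sufficiently small during the deformation. Then $F'+F''$ becomes a Morsification of $Y+f_{\p''}$, and openness of versality gives the homomorphism.
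\end{proof}

\section{Local systems over $U_{n,d}$ and monodromy groups}

Embed $E$ isometrically in a nondegenerate $\eta$-symmetric space $\Ehat$. For a subspace $F$, let $G(F)$ be the group of isometries $g$ of $\Ehat$ with $(g-1)\Ehat\subset F$. It is the pointwise stabilizer of $F^\perp$, and it does not depend on $\Ehat$. It is an extension of the isometry group of $F/\rad F$ by a unipotent group. So it is connected if $\eta=-1$, and it has two components if $\eta=1$ and $F\neq\rad F$. Its Lie algebra $\g(F)$ is $\Lambda^2F$ or $\mathrm{Sym}^2F$, spanned by the operators
$$x\cdot y:\ v\mapsto (y,v)x-\eta(x,v)y\qquad(x,y\in F).$$
These satisfy $[Z,x\cdot y]=Zx\cdot y+x\cdot Zy$. The rank of a subspace means the rank of the form on it.

\begin{lemma}\label{dense}
Let $\Delta$ be a finite set of real vectors spanning $F\subset E$, which is connected under the relation $(v,v')=\pm1$. If $\eta=1$, assume that $(v,v)=2$ on $\Delta$ and that the real span of $\Delta$ is indefinite of rank at least $3$. Then the $T_v$, $v\in\Delta$, generate a Zariski dense subgroup of $G(F)$.
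\end{lemma}

\begin{proof}
Let $H$ be the closure and $\mathfrak h$ its Lie algebra. If $\eta=-1$, then $\mathfrak h$ contains every $v\cdot v$. Taking brackets along a shortest path from $v$ to $v'$ gives $v\cdot v'\in\mathfrak h$.

Let $\eta=1$. The $T_v$ are conjugate in $H$. By \cite[4.4.2]{del}, an algebraic subgroup of an orthogonal group that contains the reflections in a spanning orbit of vectors of norm $2$ is finite or is the whole group. The action of $H$ on $F/\rad F$ is irreducible and the form is indefinite, so the image of $H$ is not finite. Hence a Levi subgroup of $H$ is a Levi subgroup of $G(F)$. It is therefore $G(F_0)$ for a complement $F_0$ of $\rad F$.

Suppose that $\g(F_1)\subset\mathfrak h$ with $F_0\subset F_1\subsetneq F$, and take $v\in\Delta\setminus F_1$. Then $F_1$ and $T_vF_1$ are distinct hyperplanes of $F_1+\C v$. Write them as $F_2\oplus\C u$ and $F_2\oplus\C u'$, with $u,u'$ orthogonal to a nonisotropic $b\in F_2$. Since $[u\cdot b,u'\cdot b]=(b,b)\,u'\cdot u$, we get $\g(F_1+\C v)\subset\mathfrak h$. The lemma follows by induction.
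\end{proof}

For the rest of this section, let $m=n+1\geq 3$, $\p=(d-1,\dots,d-1)$, and $\eta=(-1)^n$. Put $R=\rad E$. Then $V\cong E/R$, and there is a surjection
$$\Pi(\p)\to\pi_1(U_{n,d})$$
that preserves meridians and is compatible with the actions on $V$ \cite{bea,lon2}.

\begin{lemma}\label{radical}
Let $s$ be the largest point of $I(\p)$.
\begin{enumerate}
\item The space $R$ is nonzero, and $\ell$ is nondegenerate on it.
\item The map $E_{I(\p)\setminus\{s\}}\to V$ is surjective.
\item Any three distinct $e_i$ are linearly independent in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $E$ with $\bigotimes_\nu\C[t_\nu]/(1+t_\nu+\dots+t_\nu^{d-1})$ by $e_i=\prod(-t_\nu)^{i_\nu}$. This is the space of functions on $(\mu_d\setminus\{1\})^m$. The form $\ell$ is the tensor product of the forms $\ell(t^a,t^b)=\delta_{a,b}-\delta_{a+1,b}$, where $a,b\in\Z/d$. Thus each $t_\nu$ preserves $\ell$, and $\theta=\prod t_\nu$ satisfies $\ell(y,\theta x)=-\eta\,\ell(x,y)$. Since $\ell$ is unitriangular, $R=\ker(1-\theta)$. It is nonzero because $d\geq 3$, and $\ell$ is nondegenerate on it because $\theta$ is a semisimple isometry of $\ell$.

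The coefficient of $e_s$ in $x$ is $\ell(e_s,x)$. If it vanished on $R$, then translation by the $t_\nu$ would give $\ell(E,R)=0$. This proves (2).

Suppose that $0\neq x\in R$ involves at most three monomials. For some $\nu$, one of them has an exponent of $t_\nu$ shared by no other. Fix the other variables at nontrivial $d$th roots of unity with product $1$. Then $x$ becomes a nonzero polynomial of degree at most $d-2$ in $t_\nu$ that vanishes on $\mu_d\setminus\{1\}$, which is absurd.
\end{proof}

\section{Review of relative completion, and unramified cocycles}

Let $\pi\to G$ be a Zariski dense homomorphism from a finitely generated group to a reductive group. The relative completion is the universal extension of $G$ by a prounipotent group to which this homomorphism lifts. If $\mathfrak u$ is the Lie algebra of the kernel, then
$$H^1(\mathfrak u)\cong\bigoplus_M H^1(\pi,M)\otimes M^*,$$
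where $M$ runs over the irreducible representations of $G$ \cite{hain3}. So the two statements in Theorem \ref{main} are equivalent.

From now on, a \emph{cocycle} on $\Pi(f)$ is a $1$-cocycle $c$ with values in a representation $M$ of $G(E)$, where $E$ is the complexified Milnor lattice. It defines a homomorphism $\Pi(f)\to M\rtimes G(E)$. We say that $c$ is \emph{algebraic} on a subgroup if the Zariski closure of the image of that subgroup meets $M$ trivially. A coboundary is algebraic.

For $\eta=-1$, a \emph{braid pair} is a pair of meridians $\s,\tau$ with $\s\tau\s=\tau\s\tau$ whose vanishing cycles have intersection number $\pm1$. We say that $c$ is \emph{unramified} if
$$\begin{cases}
c(\s^2)=0\text{ for every meridian }\s&\text{when }\eta=1,\\
c((\s\tau)^6)=0\text{ for every braid pair }\s,\tau&\text{when }\eta=-1.
\end{cases}$$
The elements $\s^2$ and $(\s\tau)^6$ act trivially on $M$ in the respective cases. Unramified cocycles pull back to unramified cocycles under the homomorphisms of section 2.

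\begin{theorem}\label{bp}
Suppose that $I(\p)$ contains $I(3,2,2)$ or $I(2,2,2,2)$ if $\eta=1$, and that it contains $I(3,2,3,2)$ or $I(2,2,2,2,2,2)$ if $\eta=-1$. Then every unramified cocycle on $\Pi(\p)$ is algebraic.
\end{theorem}

\section{Adding one vanishing cycle}

We call $S\subset I(\p)$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item After singling out one coordinate, we have
$$S=(B\times\{0,\dots,h-1\})\cup(J\times\{h\}),$$
where $h\geq 1$, $B$ is a box with at least two sides $\geq 2$, and $J$ is a possibly empty order ideal of $B$.
\item If $\eta=-1$, then $E_S$ has rank at least $6$. If $\eta=1$, then its real span contains a subspace of signature $(8,2)$.
\end{enumerate}
By Lemma \ref{dense}, the image of $\Pi_S$ is then Zariski dense in $G(E_S)$.

In the next two lemmas, $S$ is admissible and $s=(s',h)\in I(\p)$, where $s'$ is a minimal point of $B\setminus J$. Let $A$ be the set of nonzero coordinates of $s$, and put $t=s-1_A$. The set of neighbors of $s$ in $S$ is
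$$N=\{t+1_C: C\subsetneq A\}.$$

\begin{lemma}\label{centralizer}
The element $\s_s$ commutes with a subgroup of $\Pi_S$ whose image is Zariski dense in $G(E_S\cap e_s^\perp)$.
\end{lemma}

\begin{proof}
By Theorem \ref{lonne}, $\s_s$ commutes with $\s_j$ for $j\in S\setminus N$, and with $\s_t\s_k\s_t^{-1}$ for $k\in N\setminus\{t\}$. Their vanishing cycles $e_j$ and $f_k=e_k-e_t$ form a basis of $E_S\cap e_s^\perp$. For $\eta=1$, this hyperplane is indefinite of rank at least $8$. By Lemma \ref{dense}, it remains to show that the basis is connected.

If $|A|=1$, then $S\setminus N$ is a box of dimension at least two with one corner removed, so it is connected. Let $|A|\geq 2$. We have $(f_k,f_{k'})=(e_k,e_{k'})$. So for $|A|\geq 3$ the $f_k$ are connected to one another, because the nonempty proper subsets of $A$ are connected under inclusion. For $|A|=2$, choose a coordinate $\nu\notin A$ in which $B$ has side $\geq 2$. The point $j=t+1_{\{\nu\}}$ lies in $S\setminus N$, and $t$ is its only neighbor in $N$. Hence $e_j$ is joined to both $f_k$.

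Since $S$ is connected, it now suffices to join $e_j$ to some $f_k$ whenever $j\in S\setminus N$ has a neighbor in $N$. This is possible unless $j$ is adjacent to all of $N$. In that case $j=t+1_D$ for some $D\not\subset A$, and $D$ contains every proper subset of $A$. Then $j\geq s$, which is impossible since $S$ is an order ideal.
\end{proof}

The next lemma is in the spirit of the Curtis--Tits presentation of a classical group as an amalgam.

\begin{lemma}\label{three}
If a cocycle is algebraic on $\Pi_S$, then it is algebraic on $\Pi_{S\cup\{s\}}$.
\end{lemma}

\begin{proof}
Let $\s,\tau$ be the images of $\s_s,\s_t$ in $M\rtimes G(E)$, and let $H$ be the closure of the image of $\Pi_S$. Put $F=E_{S\cup\{s\}}$, and consider its hyperplanes
$$F_0=E_S,\qquad F_1=\s F_0,\qquad F_2=\tau\s F_0.$$
By hypothesis $H\cong G(F_0)$. The Lie algebra of $H$ is therefore the image of a homomorphic section $\lambda_0:\g(F_0)\to M\rtimes\g(E)$. Conjugating by $\s$ and by $\tau\s$ gives sections $\lambda_1$ and $\lambda_2$ over $\g(F_1)$ and $\g(F_2)$.

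We have $F_0\cap F_1=E_S\cap e_s^\perp$. By Lemma \ref{centralizer}, $\lambda_0$ and $\lambda_1$ agree on $\g(F_0\cap F_1)$. The element $\tau$ lies in $H$, so it carries the pair $(\lambda_0,\lambda_1)$ to $(\lambda_0,\lambda_2)$. By the braid relation, $\s\tau$ carries it to $(\lambda_1,\lambda_2)$. Thus any two of the sections agree where both are defined.

Let $P=\langle e_s,e_t\rangle$, a nondegenerate plane. The intersection of the three hyperplanes is $K=F_0\cap P^\perp$. It has codimension $3$ in $F$: if $j$ is a neighbor of $t$ in $S$, the determinant
$$(e_s,e_t)(e_t,e_j)-(e_t,e_t)(e_s,e_j)$$
is odd. Also, $K$ has rank at least $4$. Indeed, it is a hyperplane of $F\cap P^\perp$, which has rank $\rank F-2$. This suffices if $\rank F\geq 8$. Otherwise $\rank F=\rank F_0=6$, so $\rad F\not\subset F_0$, and passing to the hyperplane does not lower the rank.

Choose two orthogonal hyperbolic planes in $K$. Choose a basis of $K$ adapted to these planes and to their orthogonal complement. Complete it to a basis of $F$ by vectors $u_0,u_1,u_2$ orthogonal to both planes, so that $F_i$ is spanned by $K$ and the $u_j$ with $j\neq i$. Every product of two basis vectors lies in some $\g(F_i)$. Hence the $\lambda_i$ glue to a linear section $\lambda$ over $\g(F)$. The $2$-cocycle
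$$\omega(x,y)=[\lambda x,\lambda y]-\lambda[x,y]\in M$$
vanishes when $x,y$ lie in a common $\g(F_i)$. We claim that $\omega=0$.

Let $a$ be a basis vector of $K$. It is orthogonal to one of the two planes. Take a basis $b,b'$ of that plane with $(b,b')=1$, and put
$$x=u_0\cdot b,\qquad y=u_1\cdot b',\qquad z=u_2\cdot a.$$
Then $\omega$ vanishes on any two of $x,y,z$. Both $xu_2$ and $xa$ are multiples of $b$, so $[x,z]$ and $y$ lie in $\g(F_0)$. Likewise $[y,z]$ and $x$ lie in $\g(F_1)$. The cocycle identity gives $\omega([x,y],z)=0$. Since $[x,y]=u_1\cdot u_0-\eta(u_0,u_1)\,b\cdot b'$, we obtain $\omega(u_0\cdot u_1,z)=0$. Every other product of basis vectors lies in a common $\g(F_i)$ with $z$. By symmetry, the kernel of $\omega$ contains every $u_i\cdot a$, and it clearly contains $\g(K)$. The kernel of a $2$-cocycle is a subalgebra, and these elements generate $\g(F)$. This proves the claim.

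So $\lambda(\g(F))$ is the Lie algebra of the connected algebraic group $H'$ generated by the three conjugates of $H^\circ$. The third conjugate of $H$ contains $(\tau\s)\tau(\tau\s)^{-1}=\s$. If $\eta=-1$, then $H$ is connected, and $H'$ is the closure of the image of $\Pi_{S\cup\{s\}}$. If $\eta=1$, then $H=H^\circ\langle\tau\rangle$ and $\tau^2=1$. Hence $\langle\s,\tau\rangle$ is a finite group normalizing $H'$, and the closure is $H'\langle\s,\tau\rangle$. In both cases the closure meets $M$ in a finite, hence trivial, subgroup.
\end{proof}

\begin{proposition}\label{propagate}
Suppose that $I(\p)$ has at least three sides $\geq 2$. A cocycle that is algebraic on $\Pi_S$ for one admissible $S$ is algebraic on $\Pi(\p)$.
\end{proposition}

\begin{proof}
Use Lemma \ref{three} to complete the last layer of $S$, so that $S$ becomes a box. If only two of its sides are $\geq 2$, add a layer in a third direction. After that, layers can be added in any direction.
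\end{proof}

\section{The singularity $Q_{10}$ and the nonvanishing of a Gysin map}

In this section $\eta=1$. The triangle singularity $Q_{10}$ is $x^2z+z^4+y^3=D_5+y^3$. With our sign convention, its Milnor lattice is $L=K\oplus U\oplus U$. Here $K$ is the positive definite root lattice $E_6$ and $U$ is the hyperbolic plane. Let $\Omega$ be a component of
$$\{\omega\in L_\C:(\omega,\omega)=0,\ (\omega,\bar\omega)<0\}.$$
Let $\Omega^\circ$ be the complement in $\Omega$ of the mirrors $\delta^\perp$, where $\delta\in L$ and $(\delta,\delta)=2$. Let $B^\circ\subset\C^9$ be the complement of the discriminant in the negative weight part of the semiuniversal deformation. This part contains a Morsification, so $\pi_1(B^\circ)\to\Pi(Q_{10})$ is surjective.

\begin{theorem}[Looijenga \cite{loo2,loo3}]\label{period}
The monodromy group $\G$ has finite index in $\OO(L)$ and acts freely on $\Omega^\circ$. The period map is an isomorphism $B^\circ\cong\G\backslash\Omega^\circ$. A small loop around $\delta^\perp$ maps to the square of a meridian with vanishing cycle $\delta$.
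\end{theorem}

For a general triangle singularity, one also removes linear sections corresponding to adjacent triangle singularities. There are none for $Q_{10}$, whose Milnor number is minimal.

\begin{proposition}\label{q10}
Every unramified cocycle on $\Pi(Q_{10})$ is a coboundary.
\end{proposition}

\begin{proof}
As $L$ is nondegenerate, we may assume that $M$ is an irreducible representation of $\OO(L_\C)$. If $M$ is trivial, then $c$ is a homomorphism with $2c(\s)=0$ for all meridians $\s$, so $c=0$.

Otherwise $M^\G=0$. By Theorem \ref{period}, the pullback of $c$ to $\pi_1(B^\circ)$ descends to the orbifold fundamental group of $\G\backslash\Omega$. This is a central extension of $\G$ by $\Z$, so its first cohomology with coefficients in $M$ is $H^1(\G,M)$. This group vanishes, because $\G$ is virtually a lattice in a simple Lie group of real rank two \cite[Ch.~IX]{mar}.
\end{proof}

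For a nondegenerate quadratic space $W$, let $\cH_k(W)$ be the space of polynomial functions of degree $k$ on its isotropic cone. The next result says that the Gysin map of the mirror divisor is nonzero on the section $(\delta,\cdot)^k$. As in \cite{pet,wat}, we test this near the boundary. Here it is enough to evaluate on real $2$-tori at a one dimensional cusp.

\begin{proposition}\label{gysin}
Let $k\geq 4$ be even. Let $c$ be a cocycle on $\Pi(Q_{10})$ with values in $\cH_k(L_\C)$. Suppose that there is a constant $\kappa$ with $c(\s^2)=\kappa\,(\delta,\cdot)^k$ for every meridian $\s$ with vanishing cycle $\delta$. Then $\kappa=0$.
\end{proposition}

\begin{proof}
Assume that $\kappa\neq 0$. Let $u,u^*$ and $v,v^*$ be standard bases of the two copies of $U$. Take $a,b\in K_\Q$ with $(a,b)=0$. The operators $a\cdot u$ and $b\cdot v$ commute. After rescaling $a$ and $b$, their exponentials $\gamma_1,\gamma_2$ lie in $\G$. For a general $z\in K_\C$ and a large real $y$, put
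$$\omega_0=u^*+iv^*+z-iyv+\xi u,$$
where $\xi$ is chosen to make $\omega_0$ isotropic. Then $(\omega_0,\bar\omega_0)=2(\operatorname{Im}z,\operatorname{Im}z)-4y<0$. Changing the signs of $v,v^*$ if necessary, we may assume that $\omega_0\in\Omega$. Consider
$$\omega(r,r')=\exp(r\,a\cdot u+r'\,b\cdot v)\,\omega_0,\qquad (r,r')\in[0,1]^2.$$
The image of this square in $\G\backslash\Omega$ is a torus.

Each $\omega\in\Omega$ defines the Euclidean norm $\|x\|^2=(x,x)+4|(x,\omega)|^2/|(\omega,\bar\omega)|$ on $L_\R$, and $|(x,x')|\leq\|x\|\,\|x'\|$. A root $\delta$ orthogonal to $\omega$ has $\|\delta\|^2=2$. On our square, $\|u\|$ and $\|v\|$ tend to $0$ as $y\to\infty$. So for large $y$, the square meets only mirrors with $(\delta,u)=(\delta,v)=0$. These have $\delta=\alpha+ju+j'v$, where $\alpha$ is a root of $K$ and $j,j'\in\Z$, and
$$(\omega(r,r'),\delta)=(z,\alpha)+r(a,\alpha)+ir'(b,\alpha)+j+ij'.$$
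For general $z$, the intersections are transverse and interior to the square, and each lies on a single mirror. Their signed number for the pair $\pm\alpha$ is $(a,\alpha)(b,\alpha)$.

Thus a commutator of lifts of $\gamma_1,\gamma_2$ to $\pi_1(B^\circ)$ is the product of the corresponding elements $\s^{\pm2}$. The value of $c$ on this commutator lies in $(\gamma_1-1)\cH_k+(\gamma_2-1)\cH_k$. It therefore vanishes at every isotropic $x\in K_\C$ orthogonal to $a$ and $b$, since $\gamma_1,\gamma_2$ fix such an $x$. This gives
\begin{equation}\label{rootsum}
\sum_\alpha(a,\alpha)(b,\alpha)(x,\alpha)^k=0.
\end{equation}
Since $\SO(K_\Q)$ is Zariski dense in $\SO(K_\C)$, equation \eqref{rootsum} holds for all orthogonal nonisotropic $a,b\in K_\C$ and all isotropic $x$ orthogonal to both. Given an isotropic $x$, choose such $a,b$, and replace them by $a+wx$ and $b+wx$. The coefficient of $w^2$ gives $\sum_\alpha(x,\alpha)^{q}=0$, where $q=k+2$.

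The polynomials $(x,\cdot)^q$ with $x$ isotropic span the harmonic polynomials of degree $q$. So each harmonic polynomial of degree $q$ has sum zero over the roots of $E_6$. Apply this to the zonal harmonic about a root. It is given by the Gegenbauer polynomial $C_q$, where $\sum_q C_q(\beta)w^q=(1-2\beta w+w^2)^{-2}$. A root has product $2,1,0,-1,-2$ with $1,20,30,20,1$ roots, respectively. Hence
$$0=C_q(1)+20\,C_q(\tfrac12)+15\,C_q(0)=\binom{q+3}{3}+20\,C_q(\tfrac12)+15(-1)^{q/2}\Bigl(\frac q2+1\Bigr).$$
Here $C_q(\frac12)$ is the coefficient of $w^q$ in $(1+w)^2(1+w^3)^{-2}$, so $|C_q(\frac12)|\leq 2(q/3+1)$. The right side equals $84$, $300$, $36$ for $q=6,8,10$, and the bound shows that it is positive for $q\geq 12$. This is a contradiction.
\end{proof}

\section{The singularity $E_6$ and the Johnson homomorphism}

In this section $\eta=-1$. The group $\Pi(3,2)$ is the Artin group of type $E_6$, and its standard generators are meridians \cite{bri}. Its Milnor lattice $W$ is nondegenerate of dimension $6$. Fix adjacent standard generators $\s,\tau$, with vanishing cycles $\delta,\delta'$, and put $\zeta=(\s\tau)^6$. The other adjacent pairs give conjugates of $\zeta$.

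\subsection{Cocycles on the Artin group}

Let $V$ be a symplectic space containing $W$. On the variety of pairs $x,y\in V$ with $(x,y)=0$, consider the function
$$D=(\delta,x)(\delta',y)-(\delta,y)(\delta',x).$$
The translates of $D^k$ span the irreducible representation $\cP_k(V)$ of highest weight $(k,k)$. By the Cartan--Helgason theorem, these are the only irreducible representations with a nonzero vector fixed by $\SL(P)\times\Sp(P^\perp)$, where $P=\langle\delta,\delta'\rangle$. The fixed line is $\C D^k$.

\begin{lemma}\label{serre}
Let $\rho$ be a lift of $\Pi(3,2)\to\Sp(W)$ to an algebraic extension of $\Sp(W)$ by a unipotent group. If $\rho(\zeta)=1$, then the Zariski closure of the image of $\rho$ has dimension at most $36$.
\end{lemma}

\begin{proof}
Every edge of the $E_6$ diagram lies in an $A_4$ subdiagram, which gives a braid group $B_5$. Its image in $\Sp_4(\Z)$ has finite index \cite{aca}. The kernel is generated by conjugates of the sixth power of a product of two adjacent generators, together with a central element \cite[Thm.~C]{bmp}. So $\rho|_{B_5}$ factors through a central extension of a lattice in $\Sp_4(\R)$, and this extension has finite abelianization. By \cite[Ch.~IX]{mar}, it has no first cohomology in any representation of $\Sp_4$. Hence the closure of $\rho(B_5)$ maps isomorphically onto $\Sp_4$.

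It follows that the standard generators have unipotent images. Their logarithms $X_i$ satisfy $[X_i,[X_i,X_j]]\in\C X_i$ for adjacent $i,j$, and $[X_i,X_j]=0$ otherwise. They generate the Lie algebra of the closure. Filter it by bracket length, as in \cite{ber}. The associated graded algebra satisfies the Serre relations. It is therefore a quotient of the positive nilpotent subalgebra of $\mathfrak e_6$, which has dimension $36$.
\end{proof}

Let $\G_3$ be the mapping class group of a closed surface of genus three, and put $\Lambda=\Lambda^3W/W$, an irreducible representation of dimension $14$. By \cite{hain2}, there is a homomorphism from $\G_3$ to $\mathcal U\rtimes\Sp(W)$ with the following properties. The group $\mathcal U$ is two-step unipotent, with abelianization $\Lambda$ and commutator subgroup $\cP_2(W)$. The induced map from the Torelli group to $\Lambda$ is the Johnson homomorphism \cite{joh1}.

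Take the Humphries curves: a chain $a_1,\dots,a_6$ and a curve $b$ meeting only $a_4$. The twists about $a_2,\dots,a_6,b$ define a homomorphism
$$\rho_J:\Pi(3,2)\to\G_3\to\mathcal U\rtimes\Sp(W).$$
The element $\zeta$ maps to a separating twist. So $\rho_J(\zeta)$ lies in $\cP_2(W)$. It is fixed by the centralizer of that twist, and hence it is a multiple of $D^2$.

The image of $\Pi(3,2)$ in $\Lambda\rtimes\Sp(W)$ is Zariski dense. Otherwise it would fix a point of the affine space $\Lambda$. The twists about $a_2,\dots,a_6$ fix no nonzero vector of $\Lambda$, so this would be their only common fixed point. It would then be fixed by the hyperelliptic involution $\iota$, which commutes with them. But the commutator of $\iota$ with the twist about $b$ is a genus one bounding pair map, and its Johnson image is nonzero \cite{joh1}.

\begin{proposition}\label{e6}
Let $c$ be a cocycle on $\Pi(3,2)$ with values in $M$.
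\begin{enumerate}
\item If $M=\cP_k(V)$ with $V\supsetneq W$ and $k\geq 2$, and if $c(\zeta)=\kappa D^k$, then $\kappa=0$.
\item If $c(\zeta)=0$ and $-1\in\Sp(W)$ acts trivially on $M$, then $c$ is a coboundary.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Every pair of vectors in $W$ is the projection of an orthogonal pair in $V$. So the $\Sp(W)$-module generated by $D^k$ may be computed in $\C[W\times W]$. The invariant second order operator defined by the symplectic form sends $D^k$ to $\pm k(k+1)D^{k-1}$, by Cayley's identity. By complete reducibility, there is an $\Sp(W)$-map $\cP_k(V)\to\cP_2(W)$ with $D^k\mapsto D^2$. We may therefore assume that $M=\cP_2(W)$.

If $\kappa\neq 0$, multiply $\rho_J$ by a suitable multiple of $c$. Since $\cP_2(W)$ is central in $\mathcal U$, this gives a homomorphism, which we can arrange to kill $\zeta$. Its image is still dense in $\Lambda\rtimes\Sp(W)$, and hence in $\mathcal U\rtimes\Sp(W)$. This group has dimension $90+14+21$, contradicting Lemma \ref{serre}.

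(2) We may assume that $M$ is irreducible. If it is trivial, then $0=c(\zeta)=12\,c(\s)$, so $c=0$. Otherwise $\dim M\geq 14$ and $M\not\cong\Lambda$. If $c$ were not a coboundary, then $\rho_J$ and $c$ would give a dense homomorphism to $(\Lambda\oplus M)\rtimes\Sp(W)$ that kills $\zeta$. This again contradicts Lemma \ref{serre}.
\end{proof}

\subsection{Rotating an extra variable}

The Johnson class itself does not extend when there is enough room in the other variables.

\begin{proposition}\label{rotation}
An unramified cocycle on $\Pi(4,3,2)$ restricts to a coboundary on $\Pi_0=\Pi_{I(1,3,2)}$.
\end{proposition}

\begin{proof}
For $0\leq r\leq 3$, let $W_r$ be the span of the layer $\{r\}\times I(3,2)$. Let $\varepsilon$ be $-1$ on $W_0$ and $1$ on $W_0^\perp\subset\Ehat$. Let $Z\subset G(E)$ be the Zariski closure of the image of the centralizer of $\Pi_0$. The group $Z$ acts on $H^1(\Pi_0,M)$ through $M$, and it fixes the restriction of $c$. We will show that $\varepsilon\in Z$. The restriction then lies in $H^1(\Pi_0,M^\varepsilon)$, and Proposition \ref{e6}(2) finishes the proof.

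We first construct an element of $\Pi(2,3,2)$. Write the Morsification as $z^3-3z_0^2z+F(x,y)$, where the critical values of $F$ are very small and the critical point $z_0$ gives the layer $0$. Replace $z_0$ by $e^{i\phi}z_0$ for $0\leq\phi\leq 2\pi$, and move the level along with the cluster of that layer. Let $O$ be a disc around the cluster with its critical values removed. We obtain a map from $S^1\times O$ to the complement of the discriminant. So the loop $\gamma$ given by $S^1$ commutes with $\Pi_0$. Near the critical point, the function is $3e^{i\phi}z_0w^2+F$ up to a constant, where $w$ is a Morse coordinate. The local monodromy is $w\mapsto -w$, so $\gamma$ acts as $-1$ on $W_0$.

Map $\gamma$ to $\Pi(4,3,2)$, and let $g\in Z\cap G(W_0+W_1)$ be its monodromy. Then $g\varepsilon\in G(W')$, where $W'=(W_0+W_1)\cap W_0^\perp$. The space $W_2$ is orthogonal to $W_0$, and its pairing with $W_1$ is unitriangular. So $W_2$ pairs perfectly with $W'$, and
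$$(g\varepsilon-1)\Ehat=(g\varepsilon-1)W_2\subset W_2+gW_2.$$
The generators in the layers $2$ and $3$ commute with $\Pi_0$, and so do their conjugates by $\gamma$. Since $g$ fixes $W_3$ pointwise, the vanishing cycles of all these elements form a connected set. By Lemma \ref{dense}, $Z$ contains $G(W_2+gW_2+W_3)$. Thus $Z$ contains $g\varepsilon$, and hence $\varepsilon$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{bp}}

Call $\p$ \emph{good} if every unramified cocycle on $\Pi(\p)$ is algebraic. We will use Proposition \ref{propagate} at each step. By the same proposition, it suffices to show that the four boxes in the statement are good. Put $J_0=\{00,10,01\}\subset I(2,2)$, which has type $A_3$.

Let $\eta=1$. The set $J=I(3,2)\setminus\{21\}$ has type $D_5$. By Lemma \ref{adjacency}, the subgroup of $\Pi(3,2,2)$ attached to $J\times I(2)$ is the image of $\Pi(Q_{10})$. This set is admissible, so $(3,2,2)$ is good by Proposition \ref{q10}. Next, the subgroup of $\Pi(2,2,2,2)$ attached to the admissible set $J_0\times I(2,2)$ is the image of $\Pi(3,2,2)$. So $(2,2,2,2)$ is good.

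Let $\eta=-1$. By Proposition \ref{rotation}, $(4,3,2)$ is good. The set $\{01,00,10,20\}\subset I(3,2)$ has type $A_4$. So Lemma \ref{adjacency} gives a homomorphism $\Pi(4,3,2)\to\Pi(3,2,3,2)$ whose image contains the subgroup attached to $I(3,1,3,2)$. Hence $(3,2,3,2)$ is good. In the same way, $J_0$ allows us to replace a side $3$ by two sides $2,2$. Doing this twice, with a permutation of the coordinates in between, shows that $(2,2,2,2,2,2)$ is good. \qed

\subsection{The residue along the discriminant}

Let $(n,d)$ be as in Theorem \ref{main}, and put $\Pi=\Pi(d-1,\dots,d-1)$ with $n+1$ entries. Theorem \ref{bp} applies to $\Pi$. Its proof also gives a homomorphism to $\Pi$ from $\Pi(Q_{10})$ if $n$ is even, and from $\Pi(3,2)$ if $n$ is odd. The Milnor lattice $W$ of this singularity is nondegenerate, so it embeds in $V$ as a proper subspace.

Let $s$ be the largest point of the box. By Lemma \ref{radical}(2), its complement is admissible. Apply Lemma \ref{centralizer} to it, and recall that all meridians are conjugate. We find that, for every meridian $\s$ with vanishing cycle $\delta\in V$, the closure in $G$ of the centralizer of $\s$ contains the stabilizer $G_\delta$.

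Let $c$ be a cocycle on $\Pi$ with values in a representation $M$ of $G$. Its \emph{residue} is the class of $c(\s)$ in $M/(\s-1)M$. By what we have just seen, the residue is fixed by $G_\delta$.

Let $M_B$ be the space of traceless self-adjoint endomorphisms of $V$. It is $\cH_2(V)$ for even $n$ and $\cP_1(V)$ for odd $n$. It cannot be excluded locally, because of the Burau type deformation of the Milnor lattice \cite{giv}.

\begin{proposition}\label{burau}
Every cocycle on $\Pi$ with values in $M_B$ has residue zero.
\end{proposition}

\begin{proof}
Let $P$ be $\C\delta$ if $\eta=1$, and a nondegenerate plane containing $\delta$ if $\eta=-1$. Let $\pi_P$ be the orthogonal projection onto $P$. The residue is fixed by $G(P^\perp)$, so it is represented by $\kappa\pi_P$ plus a scalar. Remove the scalar by adding to $c$ a multiple of the homomorphism $\s_i\mapsto 1_V$.

Over $\C[\epsilon]/(\epsilon^2)$, consider the representation $g\mapsto(1+\epsilon c(g))g$. The image of $\s$ is conjugate to $(1+\epsilon\kappa\pi_P)T_\delta$. Hence each $\s_i$ acts by $x\mapsto x-\varphi_i(x)u_i$, where $u_i\equiv e_i$ and $\varphi_i\equiv(e_i,\cdot)$ modulo $\epsilon$, and
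$$\varphi_i(u_i)=1+q,\qquad q=\eta(1+\epsilon\kappa\dim P).$$
Put $A_{ij}=\varphi_i(u_j)$. By Lemma \ref{radical}(3), the vectors occurring in each relation of Theorem \ref{lonne} are linearly independent. The three kinds of relations therefore give, respectively,
$$A_{ij}=A_{ji}=0,\qquad A_{ij}A_{ji}=q,\qquad A_{kj}=A_{ki}A_{ij}.$$
The last two imply $A_{ik}=A_{ij}A_{jk}$ on each triangle $i\to j\to k$. So the $A_{ij}$ with $i\to j$ form a $1$-cocycle on the triangulated box, with values in $1+\epsilon\C$. It is a coboundary. After rescaling the $u_i$ and $\varphi_i$, we obtain
$$A(x,y)=\ell(x,y)+q\,\ell(y,x).$$
For $x,y\in R$, both $\sum x_i\varphi_i$ and $\sum y_ju_j$ are divisible by $\epsilon$. Hence $0=A(x,y)=(q-\eta)\,\ell(y,x)$. By Lemma \ref{radical}(1), $q=\eta$, that is, $\kappa=0$.
\end{proof}

\begin{proposition}\label{unramified}
Every cocycle on $\Pi$ with values in a nontrivial irreducible representation $M$ of $G$ is unramified.
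\end{proposition}

\begin{proof}
Let $n$ be even. The vector $c(\s^2)=(1+\s)c(\s)$ is fixed by $\s$ and by $G_\delta=\OO(\delta^\perp)$. By the theory of spherical harmonics, it vanishes unless $M=\cH_k(V)$ with $k$ even. In that case it equals $\kappa(\delta,\cdot)^k$, and $\kappa$ is the same for all meridians. If $k=2$, Proposition \ref{burau} gives $\kappa=0$. If $k\geq 4$, restrict functions to the isotropic cone of $W$ and apply Proposition \ref{gysin}.

Let $n$ be odd. Let $\s,\tau$ be a braid pair whose vanishing cycles span $P$. Let $\mathrm{pr}_P$ be the equivariant projection of $M$ onto $M^{\SL(P)}$. The element $(\s\tau)^6$ is central in $\langle\s,\tau\rangle$, and $\mathrm{pr}_P\circ c$ is a homomorphism on this group. Hence
$$c((\s\tau)^6)=12\,\mathrm{pr}_P(c(\s)).$$
The right side depends only on $P$ and on the residue. It is therefore fixed by $\SL(P)\times\Sp(P^\perp)$. Since $G_\delta$ is transitive on the nondegenerate planes containing $\delta$, it vanishes for all braid pairs if it vanishes for one. It can be nonzero only if $M=\cP_k(V)$, and then it is a multiple of $D^k$. Proposition \ref{burau} excludes $k=1$, and Proposition \ref{e6}(1) excludes $k\geq 2$.
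\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume that $M$ is irreducible. The space $U_{n,d}$ is the complement of an irreducible hypersurface in a projective space $\P$. So its first homology is finite, which settles the case of trivial $M$.

Suppose that $M$ is neither trivial nor isomorphic to $V$. Take a cocycle on $\pi_1(U_{n,d})$, and let $c$ be its pullback to $\Pi$. By Proposition \ref{unramified} and Theorem \ref{bp}, $c$ is algebraic. So it is the restriction of a regular cocycle $z$ on $G(E)$. The kernel of $G(E)\to G$ is unipotent with Lie algebra $R\cdot E$, and its abelianization $R\otimes V$ is a sum of copies of $V$. The restriction of $z$ to this kernel is an equivariant homomorphism to $M$, so it is zero. Thus $z$ descends to the reductive group $G$ and is a coboundary. Since $\Pi\to\pi_1(U_{n,d})$ is surjective, the original cocycle is a coboundary.

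Finally, let $M=V$. The group $G_\delta$ has no nonzero fixed vector in $V/\C\delta$, so all residues vanish. This means that $H^1(U_{n,d},V)=IH^1(\P,V)$. Let $\X\to\P$ be the universal hypersurface. By the decomposition theorem \cite{bbd}, $H^{n+1}(\X)$ contains a subspace isomorphic to
$$IH^1(\P,V)\oplus\bigoplus_{0\leq i\leq n}H^{n+1-2i}(\P).$$
But $\X$ is a projective bundle over $\P^{n+1}$. So $H^{n+1}(\X)$ has dimension $0$ for even $n$ and $(n+3)/2$ for odd $n$, and this is the dimension of the second summand. Hence $IH^1(\P,V)=0$. \qed

\subsection{Proof of Corollary \ref{cor}}

The first statement is Theorem \ref{main} for $\mathrm{End}(M)$. For the second, the groups $H^0(U_{n,d},M)$ and $H^1(U_{n,d},M)$ vanish. So the invariant part of the extension maps isomorphically onto $\Q$. By the theorem of the fixed part \cite{sz}, it is a subvariation of mixed Hodge structure, and it gives the splitting. \qed

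\end{document}
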